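\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{propri}[prop]{Properties}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\iet}{\mathcal G}
\newcommand{\id}{\mathsf{Id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Alt}{\operatorname{Alt}}

\title[Primitive groups of interval exchange transformations]{Primitive groups of interval exchange transformations\\ The group generated by almost every pair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Dixon's theorem, two random permutations almost always generate a group containing the alternating group. We prove the analogue for interval exchange transformations. For almost every pair with irreducible permutations, not both rotations, the second derived subgroup of the group generated is as large as its jumps and discontinuities allow: it is the derived subgroup of an explicit topological full group. In particular it is infinite and simple.

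We deduce this from an analogue of the theorems of Jordan and Bochert, valid for every primitive toral group in which some non trivial element moves less than a quarter of the interval. Without any assumption on supports, we show that primitive toral groups are highly transitive.

As a consequence, we obtain a dichotomy for all finitely generated groups containing an irrational rotation. Such a group is elementary amenable if and only if its jumps are rational.
\end{abstract}

\maketitle

\section{Introduction.}

\begin{defi}
A bijection $f$ of $[0,1)$ is an {\bf interval exchange transformation (IET)} if $f(x)-x$ is constant on each piece of a finite partition into intervals $[a,b)$. These constants are the {\bf translations} of $f$, and their differences are its {\bf jumps}. The group of all IETs is $\boldsymbol{\iet}$. The set of points moved by $f$ is $\supp f$, and $|A|$ is the Lebesgue measure of $A$.

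We write $\boldsymbol{f_{\pi,\lambda}}$ for the IET that rearranges $r\ge2$ intervals of lengths $\lambda_1,\dots,\lambda_r$ according to the permutation $\pi$. It is a rotation exactly when $\pi$ is a cyclic shift. We call $\pi$ {\bf irreducible} if it preserves no set $\{1,\dots,k\}$ with $k<r$.
\end{defi}

Katok asked whether $\iet$ contains a non abelian free group. Dahmani, Fujiwara and Guirardel \cite{DFG1} found a relation between the two elements of a topologically generic pair, and Gou\"ezel \cite{Gou} has recently done the same for Lebesgue almost every pair. Guelman and Liousse \cite{GL1} proved that an irrational rotation and an IET that is not a rotation never generate a virtually nilpotent group. They also described elementary amenable groups of this kind in \cite{GL1,GL2}.

The general results in this list say what the groups are not. Our aim is to say what they are. The model is Dixon's theorem \cite{Dix}: two random permutations of $n$ letters generate a group containing $\Alt(n)$ with probability tending to $1$. The following definition gives the substitute for $\Alt(n)$.

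\begin{defi}
Let $G<\iet$ be finitely generated. Let $\boldsymbol\Lambda$ and $\boldsymbol T$ be the subgroups of $\R$ generated by the translations and by the jumps of its elements, respectively. Let $\boldsymbol\Sigma\subset\R/\Z$ be the set of points where some element of $G$, seen as a map of the circle, is discontinuous.

We denote by $\boldsymbol{\iet(T,\Sigma)}$ the set of all IETs with translations in $T$ whose discontinuities on the circle lie in $\Sigma$. It is a group in all the cases considered here (see Section \ref{cycles}).
\end{defi}

The map $g\mapsto g(x)-x \bmod T$ is a morphism $G\to\R/T$. Hence the derived subgroup $G'$ lies in $\iet(T,\Sigma)$, and $G''\subset\iet(T,\Sigma)'$. We say that $G$ is {\bf giant} if
$$G''=\iet(T,\Sigma)'$$
and this group is infinite, simple and contained in every non trivial normal subgroup of $G$.

\begin{theo}\label{dixon}
Let $g$ be a minimal IET and $\pi$ an irreducible permutation that is not a cyclic shift. For Lebesgue almost every $\lambda$, the group $\langle f_{\pi,\lambda},g\rangle$ is giant.
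\end{theo}

\begin{coro}\label{pairs}
Let $\pi,\sigma$ be irreducible permutations, not both cyclic shifts. For almost every $(\lambda,\mu)$, the group $\langle f_{\pi,\lambda},f_{\sigma,\mu}\rangle$ is giant. It contains every finite group and an infinite finitely generated simple group, and its proper quotients are metabelian. It is not residually finite, not linear, not finitely presented and not elementary amenable.
\end{coro}

Dixon's proof rests on Jordan's criterion for a primitive permutation group to contain the alternating group. Theorem \ref{dixon} also comes from a deterministic criterion.

\begin{defi}\label{deftoral}
A finitely generated group $G<\iet$ is {\bf toral} if
\begin{enumerate}
\item whenever $x,y\in(0,1)$ and $y-x\in\Lambda$, some element of $G$ is continuous at $x$ and sends $x$ to $y$;
\item $\Lambda$ has rank at least $3$, or $G$ contains an irrational rotation.
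\end{enumerate}
A {\bf block system} is a $G$-invariant equivalence relation whose graph is a finite union of segments of slope $\pm1$, countable sets being neglected. The group $G$ is {\bf primitive} if equality is its only block system.
\end{defi}

Condition (1) is the homogeneity that appears in the classification of systems of isometries \cite{GLP}.

\begin{theo}\label{jordan}
Let $G$ be a primitive toral group. If $G$ contains an element $u\ne\id$ with $|\supp u|<\frac14$, then $G$ is giant.
\end{theo}

No Diophantine condition is involved. Most of the proof makes no use of the element $u$ either, and it gives

\begin{theo}\label{high}
Let $G$ be a primitive toral group. There is a set $\Omega\subset[0,1)$ with countable complement that has the following property. If $x_1,\dots,x_k\in\Omega$ are distinct, $y_1,\dots,y_k\in\Omega$ are distinct and $y_i-x_i\in T$ for all $i$, then some $g\in G$ sends each $x_i$ to $y_i$. Moreover $T$ is dense. In particular, $G$ satisfies no law.
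\end{theo}

The next statement completes \cite[Corollary 3(1)]{GL1}. It shows that rationality of the jumps, which is behind the examples of \cite{GL1,GL2}, is the only way for such groups to be elementary amenable.

\begin{coro}\label{rot}
Let $G<\iet$ be finitely generated and contain an irrational rotation.
\begin{enumerate}
\item If $T\subset\Q$, then $G'$ is locally finite and has finite exponent.
\item If $T\not\subset\Q$, then for some $k\geq1$ the map $x\mapsto kx \bmod 1$ semiconjugates $G$ onto a giant group, with locally finite kernel.
\end{enumerate}
Thus $G$ is elementary amenable if and only if it satisfies a law, if and only if $T\subset\Q$.
\end{coro}

The proof begins with the action on pairs of points. A random walk argument shows that orbit closures are unions of segments. A segment that crosses a discontinuity forces extra invariance, and it follows that pairs have dense orbits (Section \ref{secpairs}). This makes stabilizers large (Section \ref{secstab}). We then use random iterated commutators to erase the support of an element outside a short interval, while an action of $\Alt(5)$ inside that interval keeps the element non trivial (Section \ref{secjordan}).

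Shrinking supports by commutators goes back to Bochert (see \cite{Wie}). It is used for full groups in \cite{ACTT}. In \cite{Gou} it is iterated, under a Diophantine condition, to produce a relation, and Step 3 of Proposition \ref{local} is a variant of that argument. Subgroups of topological full groups that already contain a local subgroup are studied in \cite{GV}. The difficulty here is to produce a first element supported in a short interval. The final manipulations of $3$-cycles are in the style of \cite{Mat,Nek}.

\begin{rema}
We do not know whether the assumption on supports can be removed from Theorem \ref{jordan}. Our results do not answer Katok's question, and they do not decide whether giant groups are amenable.
\end{rema}

\section{Preliminaries.}

\subsection{Notations and basic facts.}

Let $G<\iet$ be finitely generated, with $\Lambda$ dense. Fix a finite symmetric generating set $\mathcal S$ containing $\id$. Let $P$ consist of $0$, $1$ and the discontinuities of the elements of $\mathcal S$. The points of $\boldsymbol\Omega=(0,1)\setminus(P+\Lambda)$ are called {\bf generic}. The set $\Omega$ is invariant, and all elements of $G$ are continuous at its points.

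Let $\boldsymbol X\supset\Omega$ be the Cantor set obtained from $[0,1]$ by replacing each non generic $x\in(0,1)$ by two points $x^-<x^+$, and $0,1$ by $0^+,1^-$. A point of $X$ lies {\bf over} the corresponding real number. The group $G$ acts on $X$ by homeomorphisms that are locally translations. We identify the clopen subsets of $X$ with the finite unions of intervals $[a,b)$ with non generic endpoints.

\begin{defi}
For $z,z'\in(0,1)^k$, we write $\boldsymbol{z\sim z'}$ if some $g\in G$ is continuous at every $z_i$ and sends $z_i$ to $z_i'$. A union of classes of this equivalence relation is {\bf saturated}. The closure and the interior of a saturated set are saturated.

For a finite set $S\subset(0,1)$, we denote by $\boldsymbol{G_S}$ the group of elements of $G$ that are the identity near $S$.
\end{defi}

We put $[a,b]=aba^{-1}b^{-1}$.

\begin{propri}\label{basic} \
\begin{enumerate}
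\item The translations and discontinuities of all the words of length at most $n$ in $\mathcal S$ form a set whose cardinality is bounded by a polynomial in $n$.
\item If $D=\supp a\cap\supp b$, then $\supp[a,b]\subset D\cup aD\cup bD$. If $x\in D$, $a^{\pm1}x\notin\supp b$ and $b^{\pm1}x\notin\supp a$, then $(x,ax,bx)$ is a cycle of $[a,b]$.
\item Let $B$ be an interval containing $x$ and $x+t_1+\dots+t_n$. Suppose that $|t_i|+|t_j|<|B|$ whenever $t_it_j<0$. Then the steps $t_i$ can be ordered so that the path starting from $x$ stays in $B$.
\end{enumerate}
\end{propri}

Item (1) holds because translations commute, and (2) is a direct computation. For (3), as long as steps of both signs remain, one of them keeps the path in $B$; afterwards the path is monotone.

We use {\bf Imanishi's theorem} in the following form: \emph{if $H<G$ is finitely generated, the closure of an infinite $H$-orbit in $X$ is a clopen set on which $H$ acts minimally.} See \cite[Section 2.1]{DFG2}; the points $x^-$ are treated by conjugating by $x\mapsto1-x$.

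\subsection{Toral groups.}

\begin{lemm}\label{move} Let $G$ be toral.
\begin{enumerate}
\item If $x,x+t\in X$ with $t\in\Lambda$, then $x+t\in Gx$. In particular, $G$ acts minimally on $X$.
\item For every compact interval $K\subset(0,1)$ there is $\rho>0$ with the following property. If $J$ and $J+t$ are subintervals of $K$, with $|J|\le\rho$ and $t\in\Lambda$, then some element of $G$ is the translation by $t$ on a neighbourhood of $J$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) For points over $(0,1)$ this is the definition. If $G$ fixed $0^+$ or $1^-$, it would fix an interval pointwise, being finitely generated. So each of these two points can be sent over $(0,1)$.

(2) Choose finitely many generators of $\Lambda$ smaller than $|K|/4$. When $\pm t$ is one of them, the statement follows from Definition \ref{deftoral} and the Lebesgue number lemma, with some $\rho<|K|/2$. The general case follows from Properties \ref{basic}(3).
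\end{proof}

\begin{lemm}\label{relation}
Let $G$ be primitive and toral, and let $\approx$ be a $G$-invariant equivalence relation on $X$, or on $\Omega$. Suppose that $y\approx y+s$ for some $s\in T\setminus\{0\}$ and all $y$ over an open interval. Then $T$ is dense, and $y\approx y+t$ for all $t\in T$ and all $y$ such that $y+t$ is defined.
\end{lemm}

\begin{proof}
It is enough to treat the invariant equivalence relation on $X$ generated by the pairs $(y,y+s)$, since a chain of such pairs starting in $\Omega$ stays in $\Omega$. Every related pair is then of the form $(y,y+t)$ with $t\in T$, and it remains related when $y$ moves slightly in $X$. Let $D$ be the set of numbers $t$ that occur.

The set of points whose class has at least $k$ elements is open and invariant. By minimality, all classes have the same cardinality. If it were finite, compactness would make $\approx$ a non trivial block system. So the classes are infinite.

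Cover $X$ by finitely many intervals, each translated into $[\frac13,\frac23]$ by an element of $G$. One of them contains infinitely many points of a class. Hence arbitrarily small $\theta\neq0$ occur over subintervals of $[\frac13,\frac23]$. Let $K\subset(0,1)$ be a compact interval. By Lemma \ref{move}(2) and the density of $\Lambda$, if such a $\theta$ is small enough then $y\approx y+\theta$ for all $y$ over $K$.

Any $t\in D$ occurs over an interval. Moving both points by small steps $\theta$, we get $y\approx y+t$ whenever $y$ and $y+t$ lie over $(0,1)$. Therefore $D$ is stable under sums lying in $(-1,1)$. By Properties \ref{basic}(3), $D=T_0\cap(-1,1)$ for a dense subgroup $T_0$ of $T$.

For $g\in G$, the step function $gx-x \bmod T_0$ is constant on each class, and the classes over $(0,1)$ are dense. So this function is constant, and $T=T_0$. Finally, since orbits are infinite, any two points of $X$ can be sent simultaneously over $(0,1)$ (Neumann's lemma). This deals with $0^+$ and $1^-$.
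\end{proof}

\section{Orbits of pairs.}\label{secpairs}

In Sections \ref{secpairs} to \ref{secjordan}, \emph{the group $G$ is primitive and toral}.

\subsection{Moving two intervals without cutting them.}

For a square $Q=J\times J'$, let $\Lambda(Q)$ be the set of vectors $(t,t')$ such that some element of $G$ translates $J$ by $t$ and $J'$ by $t'$.

\begin{prop}\label{mobile}
There is a cofinite subset $\boldsymbol Y$ of $(0,1)$, containing $\Omega$, such that every point of $Y^2$ is the centre of an open square $Q$ for which both projections of $\Lambda(Q)$ are infinite.
\end{prop}

\begin{proof}
If $G$ contains an irrational rotation, take $Y=(0,1)$ and use the powers of this rotation that are close to the identity. So we assume that $\Lambda$ has rank $d+1\ge3$.

The orbit of $x\in[0,1)$ is $(x+\Lambda)\cap[0,1)$. We give it the graph distance defined by $\mathcal S$. Choose a basis $e_0,\dots,e_d$ of $\Lambda$ with $|e_i|<\frac12$. By Lemma \ref{move}(1) and compactness, each translation by $e_i$ is piecewise given by finitely many elements of $G$. By Properties \ref{basic}(3), the graph distance is comparable to the $\ell^1$ distance in this basis. Thus, forgetting the coordinate along $e_0$ is a quasi-isometry from the orbit onto $\Z^d$, with constants independent of $x$.

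Consider the random walk obtained by applying independent uniform elements of $\mathcal S$. It is symmetric and lazy. Volume doubling and the Poincar\'e inequality pass from $\Z^d$ to the orbits \cite{CS}, and they imply Gaussian estimates for the transition probabilities \cite{Del}. In particular, for some $C$ independent of the orbit,
$$p_n(x,y)\le Cn^{-d/2},\qquad\text{and}\qquad p_n(x,y)\ge C^{-1}n^{-d/2}\ \text{ if }\operatorname{dist}(x,y)\le\sqrt n .$$

We draw two consequences. First, there is $\kappa>0$ such that, for large $n$ and any starting point, $n$ steps increase the coordinate along $e_1$ with probability at least $\kappa$. Second, the probability of visiting a given point $o$ at some time in $[n,2n]$ is at most
$$\sum_{j=n}^{3n}p_j(x,o)\Big/\sum_{j=0}^{n}p_j(o,o)\le\varepsilon_n,$$
where $\varepsilon_n=O(n^{-1/2})$ if $d\ge3$ and $\varepsilon_n=O(1/\log n)$ if $d=2$. Put $\eta=\kappa/5$ and fix a large $n$ with $\varepsilon_n\#P\le\eta^2$.

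Let $P_r$ be the closed $r$-neighbourhood of $P$ in $\R$. For small $r$, a ball of radius $2n$ in an orbit contains at most $\#P$ points of $P_r$. Let $\varphi(x)$ be the probability that the walk from $x$ visits $P_r$ at some time in $[0,n]$, and call $x$ \emph{safe} if $\varphi(x)\le\eta$. From any starting point, the expectation of $\varphi$ after $n$ steps is at most $\eta^2$. So the position after $n$ steps is safe with probability at least $1-\eta$.

Let $x$ and $y$ be safe, and apply the same random word of length $n$ to both. With probability at least $\kappa-4\eta>0$, both trajectories avoid $P_r$, both end at safe points, and the coordinate of $x$ along $e_1$ increases. Repeating this, we obtain elements of $G$ that are translations on $(x-r,x+r)$ and on $(y-r,y+r)$ and give infinitely many images of $x$. The same holds with $x$ and $y$ exchanged.

Let $Y$ be the set of points of $(0,1)$ whose ball of radius $n$ does not meet $P$. Any two points of $Y$ are safe once $r$ is small enough.
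\end{proof}

A direction is {\bf oblique} if it is neither horizontal nor vertical. A {\bf chord} of a square is its intersection with a line.

\begin{lemm}\label{chords}
Every $z\in Y^2$ is the centre of an open square $Q_z$, equipped with an oblique direction, such that any closed saturated subset of $(0,1)^2$ meets $Q_z$ in a union of chords with this direction.
\end{lemm}

\begin{proof}
We use the sup norm. Let $Q$ be given by Proposition \ref{mobile}, with radius $10r$. If $v,w\in\Lambda(Q)$ and $\|v-w\|\le r$, then $v-w$ is realized by an element of $G$ on the concentric square of radius $9r$. Let $\Gamma<\R^2$ be generated by these differences. It contains arbitrarily small non vertical vectors and arbitrarily small non horizontal vectors. Hence the identity component of its closure contains an oblique line $\ell$.

Let $Q_z$ have radius $r/4$. By Steinitz's lemma \cite{GS}, plane vectors of norm at most $r$ with zero sum can be ordered so that all partial sums have norm at most $2r$. So any $\gamma\in\Gamma$ with $\|\gamma\|\le r$ is a sum of generators whose partial sums have norm at most $4r$, and therefore $\gamma\in\Lambda(Q_z)$. Two points of $Q_z$ on a line parallel to $\ell$ differ by a limit of such vectors.
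\end{proof}

\subsection{Density.}

Since orbits are infinite, there is a finite set $\boldsymbol\Phi\subset G$ containing $\id$ such that every point of $X$ is sent over $Y$ by some $h\in\Phi$. Let $\boldsymbol{Y'}\subset Y$ be the cofinite set of points $c$ such that every $h\in\Phi$ is continuous at $c$ and satisfies $hc\in Y$.

\begin{lemm}\label{disc}
There are $g_0\in G$ and $c,c',c''\in Y'$ such that $g_0(c^-)=c'^-$, $g_0(c''^+)=c'^+$, and $s=c''-c$ belongs to $T\setminus\{0\}$.
\end{lemm}

\begin{proof}
A group of rotations preserves congruence modulo $\frac12$. So $G$ contains an element $g_0$ that is not a rotation. Then $g_0^{-1}$ has at least two discontinuities in $(0,1)$, and at one of them, $c'$, we have $g_0^{-1}(c'^-)=c^-$ with $c<1$. Define $c''\neq c$ by $g_0^{-1}(c'^+)=c''^+$.

We may replace $g_0$ by $h_1g_0h_2^{-1}$, with $h_1$ continuous at $c'$ and $h_2$ continuous at $c$. Choose $h_1$ with $h_1c'\in Y'$. To find $h_2$, take a finite set $\Phi'\subset G$ such that every point of $X$ is sent over $Y'$ by one of its elements. First move $c$, by an element continuous at $c$, to a point at which all elements of $\Phi'$ are continuous with values in $Y'$. Then apply the element of $\Phi'$ that sends the image of $c''^+$ over $Y'$. Finally, $s$ is a jump of the new $g_0^{-1}$.
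\end{proof}

\begin{prop}\label{dense}
If $x,y\in Y$ are distinct, the class of $(x,y)$ is dense in $(0,1)^2$.
\end{prop}

\begin{proof}
Call $Z\subset(0,1)^2$ {\bf thin} if it is closed, saturated and has empty interior. Put $Z_y=\{x:(x,y)\in Z\}$. By Lemma \ref{chords}, if $Z$ is thin, any segment contained in $Z\cap Q_z$ has the direction of $Q_z$.

For $y,y'\in\Omega$, write $y\approx y'$ if there is a finite set outside which $Z_y$ and $Z_{y'}$ coincide for all thin $Z$. This is a $G$-invariant equivalence relation.

\smallskip
\noindent{\bf Step 1.} \emph{$T$ is dense, and $y\approx y'$ whenever $y'-y\in T$.}

We use the data of Lemma \ref{disc}. By Lemma \ref{relation}, it suffices to prove that $y\approx y+s$ for generic $y$ close to $c$. By compactness, it suffices to compare $Z_y$ and $Z_{y+s}$ near each point of $X$. Let $h\in\Phi$ send this point over $x_1\in Y$, and put $v=g_0h^{-1}$. Let $(m,1)$ and $(m'',1)$ be the directions of the squares centred at $(x_1,hc)$ and $(x_1,hc'')$. Let $F$ be the finite set of points $\xi$ such that $v$ is discontinuous at $\xi$ or $v\xi\notin Y$.

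We claim that if $Z$ is thin, $\xi\notin F$ is close to $x_1$, and one of $(\xi,hc)$, $(\xi,hc'')$ belongs to $Z$, then both do and $m=m''$.
\begin{quote}
Indeed, suppose that $(\xi,hc)\in Z$. The part of its chord just below it is translated by $v$ onto a segment of $Z$ ending at $(v\xi,c')\in Y^2$. By Lemma \ref{chords} at this point, the segment continues in $Z$ above the height $c'$. The map $v^{-1}$ translates the beginning of this continuation onto a segment of $Z$ starting from $(\xi,hc'')$. So $(\xi,hc'')\in Z$ and $m''=m$. The argument can be run backwards.
\end{quote}
Hence, for small $t$, the sets $Z_{hc+t}$ and $Z_{hc''+t}$ coincide near $x_1$, outside $(F+mt)\cup(F+m''t)$. Applying $h^{-1}$ gives the required comparison of $Z_{c+t}$ and $Z_{c+t+s}$.

\smallskip
\noindent{\bf Step 2.} \emph{For each $y\in\Omega$, the union of the sets $Z_y$ over all thin $Z$ is finite.}

Using $\Phi$ and compactness again, it suffices to work near a point $x_1\in Y$. Let $(m,1)$ be the direction of $Q_{(x_1,y)}$. The group $T$ is dense and finitely generated, so it contains arbitrarily small incommensurable numbers $\theta_1>0>\theta_2$. Let $R$ be the exchange of two intervals, with support centred at $x_1$, whose translations are $-m\theta_1$ and $-m\theta_2$. It is an irrational rotation of its support $B$.

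For $x\in B$, we have $x\in Z_{y+\theta_i}$ if and only if $x-m\theta_i\in Z_y$. By Step 1, there is a finite set $F$, independent of $Z$, such that $x\in Z_y\Leftrightarrow Rx\in Z_y$ for all $x\in B\setminus F$. The set $Z_y$ is not dense in $B$, because $Z$ has empty interior. So both the forward and the backward $R$-orbit of any point of $Z_y\cap B$ meet $F$. Only finitely many points have this property.

\smallskip
\noindent{\bf Step 3.} \emph{A thin set meets $Y^2$ only along the diagonal.}

Let $\mathcal E$ be the set of points of $\Omega^2$ that belong to some thin set. Near a point of $Y\times\Omega$, Step 2 shows that $\mathcal E$ is the trace on $\Omega^2$ of finitely many chords. Using $\Phi$ and compactness, $\mathcal E\cap(\Omega\times J)$ is the trace of finitely many oblique segments for some interval $J$. Finitely many images of $J$ cover $X$, so the same holds for $\mathcal E$.

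The composite relation $\mathcal E\circ\mathcal E$ is invariant and lies in finitely many lines, so its closure is thin. Thus $\mathcal E$ is transitive, and it is clearly reflexive and symmetric. If $\mathcal E$ contains a segment of slope $m$, minimality gives such segments above all of $\Omega$. Composing them yields all the slopes $m^n$, so $m=\pm1$.

Therefore $\mathcal E$ is a block system, and it has only countably many points off the diagonal. Lemma \ref{chords} finishes this step.

\smallskip
\noindent{\bf Step 4.} Let $Z$ be the closure of the class of $(x,y)$. By Step 3, it has interior points. Its boundary $\partial Z$ is thin. A pair with one generic coordinate is equivalent to a pair in $Y^2$, so $\partial Z$ has only countably many points off the diagonal. A countable set does not disconnect a triangle, hence $Z$ contains one of the two open triangles bounded by the diagonal. Some element of $G$ reverses the order of two generic points. So $Z$ has interior points in the other triangle, and contains it too.
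\end{proof}

\section{Stabilizers and proof of Theorem \ref{high}.}\label{secstab}

\subsection{Simultaneous translations.}

\begin{lemm}\label{gather}
Let $p\in(0,1)$, let $V$ be an open interval and $S$ a finite subset of $X$. Some $g\in G$ is continuous at $p$, sends $p$ into $V$ and sends $S$ over $V$.
\end{lemm}

\begin{proof}
Suppose first that $S$ is a single point. Move $p$ into $Y'$ by an element continuous at $p$, and then apply an element of $\Phi$, so that both points lie over $Y$. Now use Proposition \ref{dense}, or Definition \ref{deftoral} if they lie over the same point.

By compactness, there are then finitely many $g_j$, continuous at $p$ with $g_jp\in V$, such that each point of $X$ is sent over $V$ by one of them. They all translate some neighbourhood $V'$ of $p$ into $V$. By induction on $\#S$, send $p$ and all but one of the points of $S$ into $V'$, and then apply a suitable $g_j$.
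\end{proof}

\begin{lemm}\label{simul}
For $p\in(0,1)$ and $k\ge1$, there are $\varepsilon>0$ and a finite set $F_p\supset\{0,1\}$ of non generic points with the following property. For any $\tau\in\Lambda\cap(0,\varepsilon)$ and any $k$ points at distance more than $\tau$ from $F_p$, some element of $G$ is the translation by $\tau$ near these points and on $(p-\varepsilon,p+\varepsilon)$.
\end{lemm}

\begin{proof}
By Lemma \ref{move}(2), there is an open interval $V$ such that, for every small $\tau\in\Lambda$, some $a_\tau\in G$ translates $V$ by $\tau$. By Lemma \ref{gather} and the compactness of $X^k$, there are finitely many $g_j$, continuous at $p$ with $g_jp\in V$, such that any $k$ points are sent over $V$ by one of them. Let $F_p$ consist of $0$, $1$ and their discontinuities. One of the elements $g_j^{-1}a_\tau g_j$ has the required property.
\end{proof}

\subsection{Stabilizers are large.}

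\begin{defi}
A pair $(S,y)\in(0,1)^k\times(0,1)$ is {\bf good} if there are a compact interval $B$ with $y$ in its interior and incommensurable numbers $\theta_1,\theta_2$ with $|\theta_1|+|\theta_2|<|B|$, such that whenever $b,b+\theta_i\in B$, some element of $G_S$ is the translation by $\theta_i$ near $b$.
\end{defi}

Finitely many elements of $G_S$ suffice, so goodness is an open condition. By Properties \ref{basic}(3), $G_S$ realizes every translation of $\Z\theta_1+\Z\theta_2$ between points of $B$. Hence $B$ can be taken arbitrarily short, and the set of good pairs is saturated.

\begin{lemm}\label{many}
For $k\ge1$ and $\eta>0$, there are an open interval $B$ and a finite union $A$ of open intervals, with $|A|>1-\eta$, such that every element of $A^k\times B$ is good.
\end{lemm}

\begin{proof}
We use Lemma \ref{disc}, and Lemma \ref{simul} at $c$ and at $c'$. Let $F$ be the union of $F_c$, $g_0^{-1}(F_{c'})$ and the discontinuities of $g_0$. For small positive $\tau\in\Lambda$, let $N_\tau$ be the closed $2\tau$-neighbourhood of $F$. Thus $|N_\tau|\le C\tau$, with $C=4\#F$.

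Let $x_1,\dots,x_k\notin N_\tau$. Take $a\in G$ that is the translation by $\tau$ around $c$ and near the points $x_i-\tau$. Take $a'\in G$ that is the translation by $\tau$ around $c'$ and near the points $g_0(x_i-\tau)$. Then
$$w=g_0^{-1}a'g_0\,a^{-1}$$
is the identity near each $x_i$. It translates $(c,c+\tau)$ by $s$, because the successive images of this interval are $(c-\tau,c)$, $(c'-\tau,c')$, $(c',c'+\tau)$ and $(c'',c''+\tau)$.

Let $B$ be a short interval centred at $\frac12$, with $6C|B|<\eta$. By Proposition \ref{dense}, some $g\in G$, continuous at $c$ and $c''$, sends both arbitrarily close to $\frac12$. For small $\tau$, the element $gwg^{-1}$ translates $J=(gc,gc+\tau)$ by $\theta=gc''-gc\in\Lambda\setminus\{0\}$.

Cover $\overline B$ by at most $3|B|/\tau$ intervals $J+t$ with $t\in\Lambda$. For each of them, conjugate $gwg^{-1}$ by an element that translates $J\cup(J+\theta)$ by $t$ (Lemma \ref{move}(2)). Each interval $J+t$ comes with an image of $N_\tau$ as exceptional set. So there is a finite union of closed intervals, of measure at most $3C|B|$, such that for any $k$-tuple $S$ outside it, $G_S$ realizes the translation by $\theta$ near every point of $\overline B$.

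The number $\theta$ can be made arbitrarily small and $\Lambda$ is finitely generated. So we can do this for two small incommensurable values of $\theta$.
\end{proof}

Consider the following assertion.
\begin{quote}
$(\mathrm H_k)$ \ If $S$ consists of $k$ generic points and $y\in(0,1)\setminus S$, then $(S,y)$ is good.
\end{quote}
Assertion $(\mathrm H_1)$ is true. Indeed, the pair $(S,y)$ is then equivalent to a pair in $Y^2$, whose class meets $A\times B$ by Proposition \ref{dense}.

\begin{lemm}\label{minimal}
If $(\mathrm H_k)$ holds and $S$ consists of $k$ generic points, then every $G_S$-orbit in $X\setminus S$ is dense.
\end{lemm}

\begin{proof}
By goodness and connectedness, an orbit that has a point over a component of $(0,1)\setminus S$ is dense in that component. The points $0^+$ and $1^-$ are not fixed by $G_S$, as one sees by conjugating by an element that sends them over $(0,1)$. So the closure of an orbit is the closure of a union of components, of total measure $\beta>0$.

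The number $\beta$ is unchanged by conjugation. By Lemma \ref{gather}, we can send $S$ arbitrarily close to any $p\in(0,1)$. Thus $\beta\in\{p,1-p,1\}$ for all $p$, and $\beta=1$.
\end{proof}

\begin{prop}\label{equi}
Let $x\in\Omega$ and let $V$ be an open interval containing $x$. There is a finitely generated group $H<G_x$ such that every finitely generated group $H_0$ with $H\subset H_0\subset G$ has the following properties.
\begin{enumerate}
\item $H_0$ acts minimally on a clopen set $W$ that contains all points not over $V$.
\item For any clopen set $U$ and any $\varepsilon>0$, there is a finitely supported probability measure $\nu$ on $H_0$ such that
$$\nu\{h: hy\in U\}\le |U|/|W|+\varepsilon\qquad\text{for all }y\in W.$$
\end{enumerate}
\end{prop}

\begin{proof}
By $(\mathrm H_1)$, an irrational rotation of some clopen interval $B$ is piecewise given by finitely many elements of $G_x$. By Lemma \ref{minimal} and compactness, finitely many further elements of $G_x$ suffice to send each point not over $V$ into $B$. Let $H$ be generated by all these elements.

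Item (1) follows from Imanishi's theorem, with $W\supset B$. Finitely many $H_0$-images of $B$ cover $W$, so normalized Lebesgue measure is the only $H_0$-invariant probability measure on $W$.

Let $\nu_0$ be uniform on a finite symmetric generating set of $H_0$. If no Ces\`aro average of its convolution powers satisfied (2), a weak limit would give a $\nu_0$-stationary probability measure $m$ on $W$ with $m(U)>|U|/|W|$. So it suffices to show that a stationary measure $m$ is invariant. We recall the usual entropy argument (compare \cite{KV}).

The measure $m$ is quasi-invariant. Let $D(y,hy)=\frac{d(h^{-1})_*m}{dm}(y)$ be its Radon--Nikodym cocycle on the orbit relation, and let $p_n$ be the transition probabilities of the walk. Stationarity gives $\sum_zp_n(y,z)D(y,z)=1$. By symmetry, $D(y,z)=D(z,y)^{-1}\ge p_n(y,z)$. The quantity
$$e_n=-\int\sum_zp_n(y,z)\log D(y,z)\,dm(y)$$
is therefore at most the mean entropy of $p_n(y,\cdot)$, which is $O(\log n)$ by Properties \ref{basic}(1). The cocycle identity gives $e_n=ne_1$. So $e_1\le0$, and Jensen's inequality forces $D=1$.
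\end{proof}

\subsection{Proof of Theorem \ref{high}.}

We first prove $(\mathrm H_k)$ for all $k$. Take $A$ and $B$ from Lemma \ref{many}, with $\eta=\frac1{2k}$.

If $y$ is generic, we may conjugate and assume that $y\in B$. Apply Proposition \ref{equi} at $y$, with a short interval $V$ disjoint from $S$ and a clopen set $U$ of measure less than $\eta$ containing the complement of $A$. We get a random $h\in G_y$ that sends each point of $S$ outside $A$ with probability less than $1/k$. So $hS\subset A$ for some $h$, and $(S,y)$ is good.

If $y$ is not generic, Lemma \ref{simul} gives $(S,y)\sim(S+\tau,y+\tau)$ for all small positive $\tau\in\Lambda$. If $(S,y)$ were not good, then by openness of goodness no $(S+t,y+t)$ with $t>0$ small would be good. Some of these tuples are generic, a contradiction.

So Lemma \ref{minimal} applies to all finite sets of generic points. For $y,y'\in\Omega$, write $y\approx y'$ if $y'=gy$ for some $g\in G$ that has a fixed point. We claim that in this case $y'\in G_S\,y$ for every finite set $S\subset\Omega\setminus\{y,y'\}$.
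\begin{quote}
Indeed, $g$ fixes an interval. By Lemma \ref{minimal}, we can move the points of $S$ into this interval one at a time, fixing $y$, $y'$ and the points already placed. If $h$ is the resulting element, $h^{-1}gh$ belongs to $G_S$ and sends $y$ to $y'$.
\end{quote}
In particular $\approx$ is transitive. It is thus an invariant equivalence relation. An element with a fixed point has all its translations in $T$, and there are non trivial such elements. By Lemma \ref{relation}, the classes of $\approx$ are the traces on $\Omega$ of the cosets of $T$.

Therefore, for finite non empty $S\subset\Omega$, the orbits of $G_S$ in $\Omega\setminus S$ are the traces of the cosets of $T$. Fix an auxiliary generic point and send the $x_i$ to the $y_i$ one at a time. This proves the transitivity statement. It implies that every finite symmetric group is a quotient of a subgroup of $G$, so $G$ satisfies no law. \qed

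\section{Proof of Theorem \ref{jordan}.}\label{secjordan}

We now assume also that $G$ contains $u\neq\id$ with $|\supp u|<\frac14$.

\subsection{An element supported in a short interval.}

\begin{prop}\label{local}
Every open interval $V\subset(0,1)$ contains the support of a non trivial element of $G$.
\end{prop}

\begin{proof} \

\noindent{\bf Step 1.} \emph{We may assume that $|\supp u|<10^{-3}$.}

Put $U=\supp u$ and $p=|U|$, and take $x\in U\cap\Omega$. Proposition \ref{equi}, with a very short interval around $x$, gives a random $h\in G_x$ such that $h(ux)\in U$ has probability at most $p+\varepsilon$ and $|U\cap h^{-1}U|$ has expectation at most $p^2+\varepsilon$. So some $h\in G_x$ satisfies
$$ux\notin h^{-1}U\qquad\text{and}\qquad|U\cap h^{-1}U|\le\frac{p^2+\varepsilon}{1-p-\varepsilon}.$$
The support $h^{-1}U$ of $h^{-1}uh$ contains $x$ but not $ux$. Hence $[u,h^{-1}uh]\ne\id$. By Properties \ref{basic}(2), the measure of its support is at most three times the bound above. Since $3p/(1-p)<1$ and $\varepsilon$ is arbitrary, iteration gives non trivial elements with arbitrarily small supports.

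\smallskip
\noindent{\bf Step 2.} \emph{There are a set $S$ of five generic points and elements of $G$, with supports of measure less than $2\cdot10^{-3}$, that act on $S$ as $3$-cycles generating $\Alt(S)$.}

Take $x\in\Omega\cap\supp u$. Apply Proposition \ref{equi} at $x$, with $U=\supp u$ and with $W$ containing $u^{\pm1}x$, so that the bound in (2) is less than $\frac1{24}$. Choose $h_1,\dots,h_4$ independently with law $\nu$, and put $u_i=h_i^{-1}uh_i$. Each $u_i$ moves $x$.

The points $u_i^{\pm1}x=h_i^{-1}u^{\pm1}x$ belong to $W$. So each of the $24$ events $u_i^{\pm1}x\in\supp u_j$, $i\ne j$, has probability less than $\frac1{24}$. Choose the $h_i$ so that none of them occurs, and let $S=\{x,u_1x,\dots,u_4x\}$. By Properties \ref{basic}(2), $[u_i,u_j]$ acts on $S$ as the cycle $(x,u_ix,u_jx)$.

\smallskip
\noindent{\bf Step 3.} We may assume that $|V|<\frac12$. Let $H$ be given by Proposition \ref{equi} for $V$ and a generic point of $V$. Being finitely generated, $H$ fixes a neighbourhood of this point. By Lemma \ref{gather}, after conjugating the elements of Step 2, we may assume that $H$ fixes $S$ pointwise.

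Let $H_1$ be generated by $H$ and these elements. Let $H_0\supset H$ be the kernel of the surjection $H_1\to\Alt(S)$. It is finitely generated, so Proposition \ref{equi} provides a minimal set $W$ for it. Since $H_0$ is normal in $H_1$ and $|W|>\frac12$, the set $W$ is $H_1$-invariant.

The twenty $3$-cycles of $S$ are conjugate in $\Alt(S)$. So each such cycle $\gamma$ has a lift $a_\gamma\in H_1$ with $|\supp a_\gamma|<2\cdot10^{-3}$. It can also be written $\gamma=[\gamma',\gamma'']$, where $\gamma'$ and $\gamma''$ are $3$-cycles. Let $U$ be the union of the supports of the $a_\gamma$. Choose $\nu$ on $H_0$ such that $\nu\{h:hy\in U\}\le\frac14$ for all $y\in W$. We define random elements of $H_1$ by
$$w_{0,\gamma}=h^{-1}a_\gamma h,\qquad w_{n+1,\gamma}=[w_{n,\gamma'},w_{n,\gamma''}],$$
where $h$ has law $\nu$ and the two entries of each commutator are chosen independently. Every value of $w_{n,\gamma}$ acts on $S$ as $\gamma$, so it is non trivial.

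Let $q_n$ be the supremum, over $\gamma$ and $y\in W$, of the probability that $w_{n,\gamma}$ moves $y$. We claim that $q_{n+1}\le3q_n^2$.
\begin{quote}
Indeed, write $w_{n+1,\gamma}=[a,b]$ and $D=\supp a\cap\supp b$. If $y\in aD$, then $y\in\supp a$ and $a^{-1}y\in\supp b$. As $a^{-1}y\in W$, conditioning on $a$ bounds the probability of this event by $q_n^2$. The same bound holds for $bD$ and for $D$.
\end{quote}
Hence $q_n\le(3/4)^{2^n}$. On the other hand, all values of $w_{n,\gamma}$ have word length $O(4^n)$. By Properties \ref{basic}(1), there are a constant $C$ and, for each $n\geq1$, a partition of $W$ into at most $C^n$ intervals on which all these values are translations. So the probability that $w_{n,\gamma}$ moves some point of $W$ is at most $C^n(3/4)^{2^n}$. For large $n$, some value of $w_{n,\gamma}$ is the identity on $W$. Its support lies in $V$.
\end{proof}

\subsection{The $3$-cycles.}\label{cycles}

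If $I$, $I+s$ and $I+s'$ are disjoint, let $\boldsymbol{\gamma(I;s,s')}$ be the IET that permutes them cyclically by translations and fixes the other points.

\begin{lemm}\label{family}
For $z\in(0,1)$ and $\eta>0$, there are $s,s'\in T$ with $-\eta<s<0<s'<\eta$ and $b\in\R$ such that $\gamma([p,q);s,s')\in G$ for all $p<q$ in $b+\Lambda$ close enough to $z$.
\end{lemm}

\begin{proof}
Let $v\ne\id$ be an element of $G$ supported very close to $z$, and let $[a,b)$ be the convex hull of its support. Let $s<0$ and $s'>0$ be its translations at $b^-$ and $a^+$. They belong to $T$, since $v$ has fixed points.

Take $t\in\Lambda$ slightly smaller than $b-a$. By Lemma \ref{move}(2), $G$ contains the copy $v'$ of $v$ translated by $t$. The two supports meet exactly in $I=[a+t,b)$, and Properties \ref{basic}(2) give $[v,v']=\gamma(I;s,s')$. Translating again, we obtain $\gamma([p,q);s,s')$ for all $p<q$ near $z$ with $p\in a+\Lambda$ and $q\in b+\Lambda$. Quotients of two such elements give the lemma.
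\end{proof}

\begin{lemm}\label{restrict}
Let $\alpha,\beta\in G$ have order $3$, with $\supp\alpha=A\sqcup\alpha A\sqcup\alpha^2A$ and $\supp\beta=B\sqcup\beta B\sqcup\beta^2B$. Suppose that $\supp\alpha\cap\supp\beta=A\cap B$. Then $G$ contains the map equal to $\alpha$ on the $\alpha$-orbit of $A\cap B$ and to the identity elsewhere.
\end{lemm}

\begin{proof}
On the $\langle\alpha,\beta\rangle$-orbit of a point of $A\cap B$, the two maps act as $(123)$ and $(145)$. On the other orbits they commute. Since $\Alt(5)$ is perfect, $(123)$ is a product of commutators of words in these two cycles. Evaluate this product at $(\alpha,\beta)$.
\end{proof}

\begin{lemm}\label{allends}
There are an open interval $B_0$ and $s<0<s'$ in $T$ such that $\gamma([p,q);s,s')\in G$ for all $p<q$ in $\Sigma\cap B_0$.
\end{lemm}

\begin{proof}
Take $s,s',b$ from Lemma \ref{family} with $z=\frac12$, and a short neighbourhood $B_0$ of $\frac12$ in which its conclusion holds. Let $p\in\Sigma\cap B_0$. It suffices to show that $\gamma(I;s,s')\in G$ for one interval $I\subset B_0$ having one endpoint at $p$ and the other in $b+\Lambda$.

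Let $g\in G$ be discontinuous at $p$ on the circle. One of $g(p^+)$, $g(p^-)$ lies over $(0,1)$. The two cases being symmetric, assume that $g(p^+)=z^+$ with $z\in(0,1)$. Then $g^{-1}(z^-)=\tilde p^{\,-}$ with $\tilde p\ne p$.

Take a cycle $\beta_0$ given by Lemma \ref{family}, supported very close to $z$, with $z$ interior to its first interval. Then $\beta=g^{-1}\beta_0g$ is supported in $[p,p+\varepsilon)\cup[\tilde p-\varepsilon,\tilde p)$, and one of the three sets it permutes contains a right neighbourhood of $p$. Here $\varepsilon$ can be made as small as we wish.

Apply Lemma \ref{family} at $p$ to get $s_1,s_1'$ much smaller than $|p-\tilde p|$, $|s|$ and $s'$. Then take $\varepsilon$ much smaller than $|s_1|$ and $s_1'$. Lemma \ref{restrict} applies to $\beta$ and $\gamma(I_1;s_1,s_1')$, where $I_1$ is a very short interval around $p$. It gives an element $\beta_1=\gamma([p,q_1);s_1,s_1')$ of $G$. A second application, to $\beta_1$ and $\gamma(I_2;s,s')$, where $I_2$ is a still shorter interval around $p$ with endpoints in $b+\Lambda$, gives the result.
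\end{proof}

Let $\boldsymbol{X_\Sigma}$ be the circle in which only the points of $\Sigma$ are doubled. It is a quotient of $X$ on which $G$ acts. The set of points of $X$ over $\Sigma$ is non empty and $G$-invariant. By Lemma \ref{move}(1), it is dense, and it is preserved by every IET with translations in $\Lambda$. Hence $\boldsymbol{\mathcal F}=\iet(T,\Sigma)$ is a group of homeomorphisms of $X_\Sigma$. It is normalized by $G$.

\begin{prop}\label{order3}
Every element of order $3$ of $\mathcal F$ belongs to $G$.
\end{prop}

\begin{proof}
Call a triple $(x,x+s,x+s')$ of distinct points of $X_\Sigma$ \emph{realized} if, for every clopen set $I$ in some neighbourhood of $x$, the group $G$ contains the cycle that permutes $I$, $I+s$, $I+s'$ by rotations. The set of realized triples is $G$-invariant. Write $x\approx y$ if $x$ and $y$ are equal or joined by a chain of realized triples.

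A family of $3$-cycles whose supports form a connected hypergraph on a finite set generates its alternating group. Applying this to small disjoint neighbourhoods of the points of a finite chain, we see that any three distinct points of one class form a realized triple.

By Lemma \ref{allends}, we can apply Lemma \ref{relation} to the pull-back of $\approx$ to $X$. So $x\approx fx$ for all $f\in\mathcal F$. If $f$ has order $3$, the triple $(x,fx,f^2x)$ is thus realized for every $x\in\supp f$. Cut a clopen fundamental domain for $f$ on its support into small clopen sets. This writes $f$ as a product of elements of $G$.
\end{proof}

\subsection{End of the proof.}

Let $N\subset G$ be generated by the elements of order $3$ of $\mathcal F$. It is normal in $\mathcal F$.

Let $A$ and $C$ be clopen in $X_\Sigma$, with $|A|<|C|$. Since $T$ is dense, $C$ contains a \emph{copy} of $A$, that is, an injective image of $A$ by translations of $T$ on finitely many clopen pieces. Arcs through $0$ cause no difficulty: if $0\notin\Sigma$, an element that moves $0$ has the jump $1$, so $1\in T$.

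We claim that for any $f\in\mathcal F$ and any non empty clopen set $C$, some element of $Nf$ is supported in $C$.
\begin{quote}
Indeed, cut the complement of $C$ into clopen sets $A_1,\dots,A_m$ of measure less than $|C|/5$. Suppose that $f$ is the identity on $A_1,\dots,A_{j-1}$. Take disjoint copies $A',A''$ of $A_j$ in $C\setminus fA_j$. Compose $f$ with a $3$-cycle $(fA_j,A',A'')$ and then with a $3$-cycle $(A',A_j,A'')$, chosen so that the result is the identity on $A_j$. It is still the identity on $A_1,\dots,A_{j-1}$.
\end{quote}
Taking two disjoint sets $C$ shows that $\mathcal F/N$ is abelian. So $G''\subset\mathcal F'\subset N$.

Now let $M$ be a non trivial subgroup of $G$ normalized by $N$. Choose $m\in M$ and a non empty clopen set $C$ with $mC\cap C=\emptyset$. For $a,b\in N$ supported in $C$, we have $[a,b]=[[a,m],b]\in M$.

Let $\gamma\in\mathcal F$ have order $3$ and permute cyclically three clopen sets of measure less than $|C|/10$, fixing the other points. Add five further disjoint copies of these sets inside $C$. The eight sets are permuted by a copy of $\Alt(8)$ in $N$ that contains $\gamma$. This simple group meets $M$ non trivially, so $\gamma\in M$. Such elements $\gamma$ generate $N$, hence $N\subset M$.

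Thus $N$ is simple and lies in every non trivial normal subgroup of $G$. It contains all finite alternating groups, so it is infinite and perfect. Therefore $N\subset G''$, and $G''=\mathcal F'=N$. \qed

\section{Proofs of Theorem \ref{dixon} and Corollaries \ref{pairs} and \ref{rot}.}

\subsection{Proof of Theorem \ref{dixon}.}

Put $f=f_{\pi,\lambda}$ and $G=\langle f,g\rangle$. Let $\mathcal V$ be the $\Q$-span of $1$ and the translations of $g$. Let $L=\sum_i\Z\lambda_i$; it contains the translations of $f$. The following two conditions hold for almost every $\lambda$, the second one by \cite[Theorem 1.4]{Vee}.
\begin{enumerate}
\item[(a)] The numbers $\lambda_1,\dots,\lambda_{r-1}$ are $\Q$-independent modulo $\mathcal V$. Hence $L\cap\mathcal V=\Z$.
\item[(b)] For every $\varepsilon>0$, there are an interval $J$ and an integer $n$ such that $J,fJ,\dots,f^{n-1}J$ are disjoint intervals, $f$ is a translation on each of them, $n|J|>1-\varepsilon$ and $|J\cap f^nJ|>(1-\varepsilon)|J|$.
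\end{enumerate}
By (a) and Keane's theorem \cite{Ke}, all forward and backward orbits of $f$ are dense, and the points $\lambda_1+\dots+\lambda_i$, $1\le i<r$, have infinite and pairwise disjoint orbits.

In (b), $f^n$ translates $J$ by some $\delta\in L$ with $0<|\delta|<\varepsilon|J|$. It is the translation by $\delta$ on $\bigcup_{i<n}f^i(J\cap(J-\delta))$, a set of measure at least $1-2\varepsilon$. As $\varepsilon\to0$, we have $n\to\infty$ and $|J|\to0$.

Note also that \emph{$f$ commutes with no non trivial rotation}. Such a rotation would preserve the set of discontinuities of $f$ on the circle. But this set is finite and non empty, and its points have irrational differences.

We check the hypotheses of Theorem \ref{jordan}.

\smallskip
\noindent{\bf Small supports.} The support of $[f^n,g]$ has measure $O(\varepsilon)$. If this commutator were trivial, the step function $f^nx-x \bmod\mathcal V$ would be $g$-invariant, hence constant. The jumps of $f^n$ would lie in $L\cap\mathcal V=\Z$. Then $f^n$ would be a non trivial rotation commuting with $f$, which is impossible.

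\smallskip
\noindent{\bf $G$ is toral.} Being minimal, $g$ translates some open interval $I$ by an irrational number $t$. By (a), $t\notin\Q L$. The translations of $f$ span a subspace of $\Q L$ of dimension at least $2$, so $\Lambda$ has rank at least $3$.

Put $\eta=|I|/10$ and take $\varepsilon$ small. Let $J_0$ be obtained from $J$ by removing a length $\eta|J|$ at each end, and let $M=\bigcup_{i<n}f^iJ_0$. Then
$$|I\cap M\cap g^{-1}M|\ge6\eta-2\varepsilon>2|J|.$$
So there are $x,x'\in J_0$ and $i,j<n$ with $f^iJ\subset I$ and $gf^ix=f^jx'$. The element $f^{-j}gf^i$ is the translation by $\theta=x'-x$ on $J\cap(J-\theta)$. We have $|\theta|+|\delta|<|J|$. Moreover $\theta\in t+L$, so the group $\Gamma=\Z\theta+\Z\delta$ is dense. By Properties \ref{basic}(3), any two interior points of $J$ that differ by an element of $\Gamma$ are equivalent for $\sim$.

Let $p\in(0,1)$. The discontinuities of $f^{-1}$ are images, by $f$ or $f^2$, of points $\lambda_1+\dots+\lambda_i$. So Keane's theorem shows that either all positive powers or all negative powers of $f$ are continuous at $p$. One of these powers sends $p$ into the interior of $J$. Hence points near $p$ that differ by an element of $\Gamma$ are equivalent. Proceeding by small steps, $x\sim y$ for all $x,y\in(0,1)$ with $y-x\in\Gamma$.

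Each translation $t'$ of $f^{\pm1}$ or $g^{\pm1}$ occurs on an open interval, which meets $x+\Gamma$. So every $x$ is equivalent to a point of $x+t'+\Gamma$. By induction this holds for all $t'\in\Lambda$, and $G$ is toral.

\smallskip
\noindent{\bf $G$ is primitive.} We neglect countable sets. Let $\mathcal E$ be a block system. Its segments of slope $+1$ form a block system $\mathcal E^+$. Put
$$D(x)=\{y-x:(x,y)\in\mathcal E^+\}.$$
The image of $D(x)$ in $\R/\mathcal V$ is a $g$-invariant step function of $x$, so it is constant. Since $D(y)=D(x)-(y-x)$ for $(x,y)\in\mathcal E^+$, this image is a finite subgroup of $\R/\mathcal V$. It is therefore trivial, and $D(x)\subset\mathcal V$. The same argument with $f$ gives $D(x)\subset\Q L$. Hence $D(x)\subset\Q$.

For $(x,y)\in\mathcal E^+$, the number $(fy-fx)-(y-x)$ now lies in $\Q\cap L=\Z$. Thus $f$ commutes with the rotation by $y-x$ along a dense orbit, hence everywhere. So $y=x$, and $\mathcal E^+$ is equality.

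Suppose that $\mathcal E$ contains a segment of slope $-1$. By minimality and the triviality of $\mathcal E^+$, its segments of slope $-1$ form the graph of an involution $\iota$ commuting with $f$. The functions $\chi(x)=x+\iota x$ and $\tau(x)=fx-x$ are step functions, and
$$\chi\circ f-\chi=\tau+\tau\circ\iota .$$
As in the definition of the Sah--Arnoux--Fathi invariant, associate to a step function with values $a_j$ on intervals $I_j$ the tensor $\sum_j|I_j|\otimes a_j\in\R\otimes_\Q\R$. This tensor is unchanged by composition with a piecewise isometric bijection. We get $2\sum_i\lambda_i\otimes\tau_i=0$, where the $\tau_i$ are the translations of $f$. Since the $\lambda_i$ are independent, $f=\id$, a contradiction. \qed

\subsection{Proof of Corollary \ref{pairs}.}

We may assume that $\pi$ is not a cyclic shift. For almost every $(\lambda,\mu)$, the map $g=f_{\sigma,\mu}$ is minimal by \cite{Ke}, and conditions (a) and (b) hold. So $G$ is giant, and its proper quotients are metabelian.

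We saw that $G''$ contains all finite alternating groups. As $G''$ is infinite and simple, $G$ is not residually finite. Hence it is not linear, by Mal'cev's theorem. It is not finitely presented, since finitely presented subgroups of $\iet$ are residually finite \cite[Theorem 7.1]{DFG1}.

Take $p\in\Sigma\cap(0,1)$ and small incommensurable numbers $0<\theta<\omega$ in $T$. Consider the IETs supported in $[p,p+\omega)$ with translations in $\Z\theta+\Z\omega$ and discontinuities in $p+\Z\theta+\Z\omega$. They form a subgroup of $\iet(T,\Sigma)$, which is the topological full group of a Sturmian subshift. Its derived subgroup lies in $G$, and it is infinite, simple and finitely generated \cite{Mat}. Such a group is not elementary amenable \cite[Corollary 2.4]{Chou}. \qed

\subsection{Proof of Corollary \ref{rot}.}

The IETs with translations in $\frac1k\Z$ identify with step maps from $[0,\frac1k)$ to the symmetric group on $k$ letters. They form a locally finite group of finite exponent. This proves (1), as well as the assertion on the kernel in (2).

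Suppose that $g\in G$ has an irrational jump. If $G$ preserves congruence modulo $\frac1k$, no continuity interval of $g$ is longer than $\frac1k$, for otherwise $gx-x$ would be constant modulo $\frac1k$. So there is a largest such $k$. The map $x\mapsto kx$ semiconjugates $G$ onto a group $\overline G<\iet$ that contains an irrational rotation $R$.

If an element of $\overline G$ coincides with some rotation on an arc, then near any point of the circle one of its conjugates by a power of $R$ coincides with that rotation. So $\overline G$ is toral.

A block system invariant under $R$ contains no segment of slope $-1$, and its classes are the orbits of a finite group of rotations. By the maximality of $k$, the group $\overline G$ is primitive. In particular it contains an element $h$ that is not a rotation. If $R^n\neq\id$ is close to the identity, it does not preserve the set of discontinuities of $h$ on the circle. Then $[R^n,h]$ is non trivial and has small support. By Theorem \ref{jordan}, $\overline G$ is giant.

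Finally, $\overline G$ satisfies no law by Theorem \ref{high}, and it is not elementary amenable by the proof of Corollary \ref{pairs}. The same is then true of $G$. \qed

\end{document}
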